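\documentclass[12pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{constr}{Construction}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\load}{load}

\title{Perfect Matchings in Hypergraphs\\ with an Arbitrarily Small Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
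  The gap of a $k$-uniform hypergraph measures how far it is from having a nonconstant labeling of
  its vertices by unit complex numbers with product one on every edge. Every divisibility
  obstruction has gap zero. We prove a converse: if $k|n$ and $n$ is large, then an almost
  $d$-regular $k$-uniform hypergraph on $n$ vertices with any fixed positive gap has a perfect
  matching, provided that its pair degrees are at most $d\exp(-C(\log\log n)^2)$. No uniform edge
  distribution, symmetry or supply of short cycles is assumed. As an application, we find the sharp
  bound on the Friedman--Wigderson second eigenvalue that forces a perfect matching under the same
  degree conditions. At density $p$ it is asymptotically $pn^{3/2}/\sqrt3$ for $k=3$ and
  $2^{1-k/2}pn^{k/2}$ for $k\ge8$. Earlier sufficient conditions were smaller by a power of $p$.
\end{abstract}

\section{Introduction}

Let $H$ be a $k$-uniform hypergraph, or $k$-graph, on an $n$-element vertex set $V$. We identify $H$
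with its edge set. We call $H$ \emph{$(d,\eta)$-regular} if $d>0$ and every vertex lies in
$(1\pm\eta)d$ edges, and we write $\Delta_2(H)$ for the largest number of edges containing a pair of
vertices. A vertex set is \emph{matchable} if it is a disjoint union of edges, so $H$ has a perfect
matching exactly when $V$ is matchable.

By the theorem of Frankl-R\"odl~\cite{FR} and Pippenger, an almost regular $k$-graph with small pair
degrees has a matching that covers almost every vertex. Covering the last vertices is much harder.
For dense $k$-graphs, Keevash and Mycroft~\cite{KM} developed a theory in which the only obstructions
are space barriers and divisibility barriers. For sparse $k$-graphs, Keevash~\cite{Kee} asked for a
general sufficient condition for a perfect matching, and Ehard-Glock-Joos~\cite{EGJ} described the
search for such pseudorandomness conditions as wide open.

\begin{problem}\label{prob}
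  What must be added to the hypotheses of Pippenger's theorem to force a perfect matching?
\end{problem}

For regular graphs of large degree and even order, any fixed spectral gap is enough. The known
answers for $k\ge3$ require far more. For $f_1,\dots,f_k\in\mathbb{R}^V$, let $\tau(f_1,\dots,f_k)$
be the sum of $f_1(v_1)\cdots f_k(v_k)$ over all ordered edges $(v_1,\dots,v_k)$. Put
$p=k!|H|/n^k$. The second eigenvalue of Friedman and Wigderson~\cite{FW}, in the form used
in~\cite{HHM,LM}, is
\[
  \lambda_2(H)=\max\Big\{\Big|\tau(f_1,\dots,f_k)-p\prod_{i=1}^k\sum_{v\in V}f_i(v)\Big| :
  f_i\in\mathbb{R}^V,\ \|f_i\|_2=1\Big\}.
\]
It should be compared with $pn^{k/2}$, the value of $\tau$ on constant unit vectors. Lenz and
Mubayi~\cite{LM} showed that $\lambda_2(H)\le\epsilon p^{16}n^{3/2}$ forces a perfect matching in a
$3$-graph with minimum codegree $\Omega(pn)$. This was later improved as follows.

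\begin{thm}\label{thm:hhm} {\bf (H\`an-Han-Morris~\cite{HHM})}
  For $k\ge3$ and $\alpha>0$ there is an $\epsilon>0$ such that, if $n$ is large and $k|n$, every
  $n$-vertex $k$-graph with minimum degree at least $\alpha pn^{k-1}$ and
  $\lambda_2(H)<\epsilon p^{k/2}\cdot pn^{k/2}$ has a perfect matching.
\end{thm}

We replace the requirement that $H$ look random by the requirement that it be robustly free of
divisibility barriers. Let $\T$ be the unit circle in $\mathbb{C}$. For a complex function $\chi$ on
$V$, let $\chi(e)=\prod_{v\in e}\chi_v$ and let $m(\chi)$ be the mean of $\chi$.

\begin{definition}
  The \emph{gap} $\gamma(H)$ is the largest $\gamma$ such that every $\chi:V\to\T$ satisfies
  \[
    \frac1{|H|}\sum_{e\in H}|\chi(e)-1|^2\ \ge\ \frac{\gamma}{n}\sum_{v\in V}|\chi_v-m(\chi)|^2 .
  \]
\end{definition}

A $d$-regular graph whose nontrivial eigenvalues have absolute value at most $\lambda$ has gap at
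least $2(1-\lambda/d)$. On the other hand, if the vertices of $H$ have a nonconstant labeling by a
finite abelian group in which all edges have the same sum, then a suitable character shows that
$\gamma(H)=0$. Our main result answers Problem~\ref{prob} in the same way as for graphs, at the cost
of a slightly stronger bound on the pair degrees.

\begin{thm}\label{thm:main}
  Let $k\ge2$ and $\gamma>0$. There exist $\eta>0$, $C_0$ and $n_0$ such that the following holds
  for $n\ge n_0$ with $k|n$. If $H$ is a $(d,\eta)$-regular $k$-graph on $n$ vertices with
  \[
    \Delta_2(H)\le d\exp\big(-C_0(\log\log n)^2\big)\qquad\text{and}\qquad\gamma(H)\ge\gamma,
  \]
  then $H$ has a perfect matching.
\end{thm}

If $H'\subseteq H$ has the same vertex set as $H$, then $\gamma(H)\ge\gamma(H')|H'|/|H|$. So in
Theorem~\ref{thm:main} it is enough that one percent of the edges have a gap. The other edges are
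subject only to the degree conditions, and they may form clusters and parity obstructions at every
scale. The theorem also applies to linear $k$-graphs whose degree is quasi-polylogarithmic in $n$.
These may have no short cycles, and hence no absorbers of bounded size.

Labelings by abelian groups are also the basic obstruction in work of
Kuperberg-Lovett-Peled~\cite{KLP} on designs of large index and of Bhangale-Khot-Minzer~\cite{BKM}
on constraint satisfaction. For Hamilton cycles in graphs, weak expansion hypotheses were recently
treated by Brada\v{c}-Janzer~\cite{BJ} and M\"uyesser~\cite{Muy}.

Since $\gamma$ is arbitrary, Theorem~\ref{thm:main} can be used to locate exact thresholds. Let
\[
  c_3=1/\sqrt3,\qquad c_k=\min\{1/k,\ 2^{1-k/2}\}\quad\text{for }k\ge4,
\]
so that $c_k=2^{1-k/2}$ for all $k\ge8$.

\begin{thm}\label{thm:eigen}
  Let $k\ge3$ and $\epsilon>0$. There exist $\eta>0$, $C_0$ and $n_0$ such that the following holds
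  for $n\ge n_0$ with $k|n$. If $H$ is a $(d,\eta)$-regular $k$-graph on $n$ vertices with
  $\Delta_2(H)\le d\exp(-C_0(\log\log n)^2)$ and
  \[
    \lambda_2(H)\le(c_k-\epsilon)\,pn^{k/2},
  \]
  then $H$ has a perfect matching.
\end{thm}

The next result shows that $c_k$ cannot be increased when $k=3$ or $k\ge8$.

\begin{thm}\label{thm:sharp}
  Let $c_3^*=1/\sqrt3$ and $c_k^*=2^{1-k/2}$ for $k\ge4$. For $k\ge3$, $\epsilon>0$ and all large
  $n$ with $k|n$, there is a $(d,o(1))$-regular $k$-graph $H$ on $n$ vertices such that
  \begin{itemize}
    \item $\Delta_2(H)=O(d/n)$,
    \item $\lambda_2(H)\le(c_k^*+\epsilon)\,pn^{k/2}$,
    \item $H$ has no perfect matching.
  \end{itemize}
\end{thm}

Theorem~\ref{thm:eigen} removes the factor $p^{k/2}$ from Theorem~\ref{thm:hhm}, although it assumes
more about the degrees. We do not determine the best constant for $4\le k\le7$, and we do not know
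whether $\Delta_2(H)=o(d)$ suffices in Theorem~\ref{thm:main}.

Our proof uses the absorbing method of R\"odl-Ruci\'nski-Szemer\'edi~\cite{RRS}, but the absorbers
are found by counting. The family of matchable sets has measure $e^{-o(n)}$ and is closed under
adding a disjoint edge. We show that the gap makes any such family nearly insensitive to changes at
a typical vertex, apart from the residue of the size modulo $k$. We can therefore intersect the
family with its translates many times without emptying it, as in Szemer\'edi's cube
lemma~\cite{Sze}. Any set in the intersection is an absorber for most vertices. The exceptional
vertices are then treated in the same way at smaller and smaller scales.

Section~\ref{sec:tools} collects our tools and reduces Theorem~\ref{thm:main} to the existence of an
absorbing set. Families closed under adding edges are studied in Section~\ref{sec:closed}, and the
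absorbing set is built in Section~\ref{sec:absorb}. The constructions for Theorem~\ref{thm:sharp}
are in Section~\ref{sec:constr}, and Theorem~\ref{thm:eigen} is proved in Section~\ref{sec:eigen}.

\section{Tools}\label{sec:tools}

In Sections~\ref{sec:tools}--\ref{sec:absorb}, $H$ satisfies the hypotheses of
Theorem~\ref{thm:main}, $\gamma\le1$, and $n$ is large. Set
\[
  \eta=\frac{\gamma}{25k},\qquad \delta=2e^{-C_0(\log\log n)^2},\qquad
  \ell=\lceil\log^2n\rceil,\qquad \rho=\ell^{-4},\qquad \xi=\ell^{-10k}.
\]
The letters $c$ and $C$ denote positive constants which may change from line to line. They depend on
$k$, $\gamma$ and earlier constants of the same kind, but never on $C_0$. We choose $C_0$ last, so
that $e^{C(\log\log n)^2}\delta^c\le\delta^{c/2}$ for the finitely many pairs $c,C$ that occur. An
event is \emph{likely} if it has probability at least $1-\delta^c$.

A \emph{weighted family} consists of nonempty sets $e$ of size at most $k$, called edges, with
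weights $y_e\ge0$. Repeated edges are allowed. We write $y(v)$ and $y(u,v)$ for the total weight of
the edges containing $v$, and containing two distinct vertices $u,v$. The family is
\emph{$\theta$-spread} if $y(v)\le1$ and $y(u,v)\le\theta$ for all $u,v$. Throughout, $\theta$ is a
fixed positive power of $\delta$. The closed unit disc is $\D$.

Most of the work lies in the following proposition, which is proved in
Section~\ref{sec:absorb}.

\begin{prop}\label{prop:absorb}
  There are disjoint sets $A,X\subseteq V$ with the following properties.
  \begin{itemize}
    \item[(i)] Every vertex $v$ lies in at most $\eta d$ edges that meet $(A\cup X)\sm\{v\}$.
    \item[(ii)] Every vertex $v$ lies in at least $\xi^kd$ edges contained in $X\cup\{v\}$.
    \item[(iii)] If $Y\subseteq X$ and $k$ divides $|A\cup Y|$, then $A\cup Y$ is matchable.
  \end{itemize}
\end{prop}

\subsection{Fractional and Almost Perfect Matchings}

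\begin{lemma}\label{lem:frac}
  Let $Z\subseteq V$, and suppose that each $v\notin Z$ lies in at most $\eta d$ edges meeting $Z$.
  Then $H-Z$ has edge weights in $[\frac1{2d},\frac3{2d}]$ which sum to one at every vertex.
\end{lemma}

\begin{proof}
For $\phi:V\to\mathbb{R}$ let $\phi[e]=\sum_{v\in e}\phi_v$ and $\Sigma=\frac1d\sum_{e\in H}|\phi[e]|$.
Since $|H|\ge dn/2k$,
\begin{equation}\label{eq:gap0}
  \frac1d\sum_{e\in H}|\chi(e)-1|^2\ge\frac\gamma{2k}\sum_v|\chi_v-m(\chi)|^2
  =\frac{\gamma}{4kn}\sum_{u,v}|\chi_u-\chi_v|^2 .
\end{equation}
Apply this to $\chi=e^{it\phi}$ and integrate, using
$\int_0^\infty|e^{ita}-1|^2t^{-2}\,dt=\pi|a|$. We obtain
$\Sigma\ge\frac\gamma{4k}\sum_v|\phi_v-m(\phi)|$. Almost regularity gives
$\Sigma\ge n|m(\phi)|-\eta\|\phi\|_1$. Together these imply
$\Sigma\ge\frac{\gamma}{5k}\|\phi\|_1=5\eta\|\phi\|_1$. If $\phi$ vanishes on $Z$, it follows that
$\frac1{2d}\sum_{e\in H-Z}|\phi[e]|\ge2\eta\|\phi\|_1$. By the separating hyperplane theorem, every
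vector in $[-2\eta,2\eta]^{V\sm Z}$ is the vector of vertex sums of some weights in
$[-\frac1{2d},\frac1{2d}]$ on $H-Z$. Use such weights to correct the constant weight $1/d$.
\end{proof}

From now on $x$ denotes the weighting obtained for $Z=\emptyset$. It is $\delta$-spread. Let
$\gamma_1=\gamma/8k$. By \eqref{eq:gap0}, every $\chi:V\to\T$ satisfies
\begin{equation}\label{eq:gap}
  \sum_ex_e|\chi(e)-1|^2\ge2\gamma_1\sum_v|\chi_v-m(\chi)|^2 .
\end{equation}
Setting $\chi=1$ outside a set $F$, we deduce that
\begin{equation}\label{eq:dirichlet}
  \sum_ex_e|\chi(e\cap F)-1|^2\ge\gamma_1\sum_{v\in F}|\chi_v-1|^2\qquad\text{whenever }|F|\le n/2 .
\end{equation}

We use the following case of a theorem of Ehard-Glock-Joos~\cite{EGJ}. Let $r\ge2$,
$\epsilon=1/(100r^2)$, and let $\Delta$ be large. Suppose that an $r$-graph has maximum degree at
most $\Delta$, pair degrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\epsilon^2})$ edges.
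Given at most $\exp(\Delta^{\epsilon^2})$ nonnegative functions on its edges, each with sum at least
$\Delta^{3/2}$ times its maximum, there is a matching that carries a
$(1\pm\Delta^{-\epsilon})/\Delta$ proportion of the sum of each function.

\begin{lemma}\label{lem:nibble}
  Consider a $\theta$-spread family on a set $R$ with $|R|\le n$, and at most $n$ functions
  $f:R\to[0,1]$. There is a matching whose uncovered set $L$ satisfies, for each $f$,
  \[
    \sum_{v\in L}f(v)\le\sum_{v\in R}f(v)\big(1-y(v)+\delta^c\big)+\theta^{-1/4}.
  \]
\end{lemma}

\begin{proof}
Split the singleton edges into copies of weight at most $\theta$. Let $D=\theta^{-1/3}$ and keep each
edge independently with probability $Dy_e$. By Chernoff's bound we may assume that the degrees are
$Dy(v)\pm D^{2/3}$ and the pair degrees are at most $D^{1/2}$. Pad each edge to size $k+1$ with new
vertices of its own. Apply the theorem above with $\Delta=D+D^{2/3}$ to those functions
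$e\mapsto\sum_{v\in e\cap R}f(v)$ whose sum is at least $k\Delta^{3/2}$. For the other functions the
desired bound holds for every matching.
\end{proof}

\begin{lemma}\label{lem:haxell}
  Let $Y,Z\subseteq V$ be disjoint and let $r\ge1$ be an integer. Put nonnegative weights on the
  edges of $H$ with one vertex in $Y$ and the rest in $Z$. Suppose that the total weight is at least
  $a>0$ at each vertex of $Y$ and at most $a/2kr$ at each vertex of $Z$. Then we can choose $r$ of
  these edges at each vertex of $Y$ so that no vertex of $Z$ is used twice.
\end{lemma}

\begin{proof}
Replace each vertex of $Y$ by $r$ copies. By Haxell's theorem~\cite{Hax}, there is a matching
covering all copies unless, for some $j$, the edges at some $j$ copies can all be met by
$(2k-3)(j-1)$ vertices of $Z$. These edges come from edges of total weight at least $aj/r$, so at
least $2kj$ vertices are needed.
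\end{proof}

\subsection{Pinning and Sampling}

\begin{lemma}\label{lem:conc}
  Give independent random labels to the vertices of a $\theta$-spread family, and let
  $f_e\in[0,K]$ depend only on the labels in $e$. Conditionally on the label of $v$, the sum
  $\sum_{e\ni v}y_ef_e$ is within $K\theta^{1/3}$ of its mean with probability at least $1-n^{-10}$.
\end{lemma}

\begin{proof}
This is the bounded differences inequality, since $\sum_uy(u,v)^2\le k\theta$.
\end{proof}

Next, conditioning on a few variables makes most edges nearly independent. The idea comes from
global correlation rounding~\cite{BRS,RT}; see also~\cite{BH}. We write $\mathrm{H}$ for entropy,
$\mathrm{I}$ for mutual information, and $O_T=(O_v)_{v\in T}$.

\begin{lemma}[Pinning Lemma]\label{lem:pin}
  Consider a $\theta$-spread family on $R$, and random variables $O_v$, $v\in R$, each taking at
  most $2/\delta$ values. There is a set $T\subseteq R$ such that
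  \[
    |T|+\sum_{e\cap T=\emptyset}y_e\,\E\Big\|\law(O_e\mid O_T)-\bigotimes_{v\in e}\law(O_v\mid O_T)\Big\|_1
    \le\delta^c|R| .
  \]
\end{lemma}

\begin{proof}
Let $t_0=\theta^{1/(k+1)}$. Choose $t$ uniformly from $[t_0,2t_0]$ and put each vertex in $T$ with
probability $t$. For fixed $t$ let $J_t(u,v)=\E_T\,\mathrm{I}(O_u;O_v\mid O_{T\sm\{u,v\}})$. Then
\[
  \sum_{u\ne v}J_t(u,v)=-\frac{d}{dt}\,\E_T\,\mathrm{H}(O_v\mid O_{T\sm\{v\}}),
  \qquad\text{so}\qquad \E_t\sum_{u\ne v}J_t(u,v)\le\frac{\log(2/\delta)}{t_0}.
\]
Let $e=\{v_1,\dots,v_r\}$ be disjoint from $T$. By the chain rule, the expected relative entropy
between the two laws in the statement is
\[
  \sum_{j<i}\mathrm{I}(O_{v_i};O_{v_j}\mid O_{T\cup\{v_1,\dots,v_{j-1}\}}).
\]
The expectation over $T$ of one term, restricted to the event $e\cap T=\emptyset$, is at most
$t^{2-k}J_t(v_i,v_j)$. The weighted sum of the relative entropies therefore has expectation at most
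$\theta t_0^{1-k}|R|\log(2/\delta)=t_0^2|R|\log(2/\delta)$. Since $\sum_ey_e\le|R|$ and
$\E|T|\le2t_0|R|$, Pinsker's inequality and Cauchy-Schwarz finish the proof.
\end{proof}

As a consequence, inequalities such as \eqref{eq:gap} pass to random subsets with a small additive
error. See~\cite{BHHS} for related results.

\begin{lemma}[Sampling Lemma]\label{lem:sample}
  Let $Q(w)=\sum_ea_ew(e)$ be a multilinear polynomial in $s$ variables with real coefficients, such
  that the weights $|a_e|/C$ are $\delta$-spread and $\re Q\le Q(1,\dots,1)$ on $\T^s$. Let
  $\zeta_v\in\{0,1/p_v\}$ be random variables of mean one, where $p_v\ge p_0$. Suppose that they can
  be split into two classes, each consisting of mutually independent variables, and that the
  variables in each monomial are independent. Then it is likely that
  \[
    \sum_ea_e\zeta(e)\big(1-\re w(e)\big)\ge-p_0^{-k}\delta^cs\qquad\text{for all }w\in\D^s .
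  \]
\end{lemma}

\begin{proof}
The real part of a multilinear polynomial attains its maximum over $\D^s$ on $\T^s$. Let
$\Xi=\max_w\re Q(\zeta w)-Q(\zeta)$. Then $\Xi\ge0$ and $\E Q(\zeta)=Q(1,\dots,1)$. By Markov's
inequality it suffices to show that $\E\Xi\le p_0^{-k}\delta^cs$.

Round the coordinates of a maximizer $w\in\T^s$ to roots of unity of order $\lceil1/\delta\rceil$,
and apply Lemma~\ref{lem:pin} to $O_v=\zeta_vw_v$. With $z_v=\E[O_v\mid O_T]$ we get
\[
  \E\max_w\re Q(\zeta w)\le\E\re Q(z)+p_0^{-k}\delta^cs .
\]
Now $|z_v|\le\E[\zeta_v\mid O_T]$, and independence within the two classes gives
$\sum_v\mathrm{I}(\zeta_v;O_T)\le2\mathrm{H}(O_T)\le\delta^cs$. By Pinsker's inequality, the expected
$\ell^1$ distance from $z$ to $\D^s$ is at most $p_0^{-1}\delta^cs$. Since $|z_v|\le1/p_0$, we
conclude that $\E\re Q(z)\le Q(1,\dots,1)+p_0^{-k}\delta^cs$.
\end{proof}

Finally, disjoint random sets are not independent, but the following entropy inequality, of the type
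studied in~\cite{CLL}, is a sufficient substitute.

\begin{lemma}\label{lem:disjoint}
  Suppose that each vertex independently receives at most one label $(a,r)$ from a finite set. For
  each vertex and each $a$, let the probability of a label with first coordinate $a$ be at most
  $1/2$. If each event $B_a$ depends only on the placement of the labels with first coordinate $a$,
  then $\Prob(\bigcap_aB_a)\le\prod_a\Prob(B_a)^{1/5}$.
\end{lemma}

\begin{proof}
Relative entropy is the sum over outcomes of $\varphi(q,p)=q\log(q/p)-q+p\ge0$. For $p\le1/2$ we have
$\varphi(1-q,1-p)\le2(q-p)^2\le4\varphi(q,p)$, and $\varphi$ is subadditive. Define the $a$th view of
a labeling by erasing all labels whose first coordinate is not $a$. For any distribution of the label
of one vertex, it follows that the relative entropies of the views sum to at most five times the
relative entropy of the label. By the chain rule and convexity, the same holds for any distribution
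of the whole labeling. Apply this to the distribution conditioned on $\bigcap_aB_a$. Its relative
entropy is $-\log\Prob(\bigcap_aB_a)$, and that of its $a$th view is at least $-\log\Prob(B_a)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $A$ and $X$ from Proposition~\ref{prop:absorb}, and apply Lemma~\ref{lem:frac} with
$Z=A\cup X$. Apply Lemma~\ref{lem:nibble} to the resulting weights, with $\theta=\delta$ and the
functions $v\mapsto x(u,v)/\delta$ for $u\in X$. This gives a matching of $H-Z$ whose uncovered set
$L$ satisfies $\sum_{v\in L}x(u,v)\le\delta^c$ for every $u\in X$. By (ii) and
Lemma~\ref{lem:haxell}, we can cover $L$ by disjoint edges whose other vertices lie in $X$. The set
that remains is $A\cup Y$ for some $Y\subseteq X$. Its size is divisible by $k$, so it is matchable
by (iii).
\end{proof}

\section{Closed families}\label{sec:closed}

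The results of this section will be applied to several auxiliary hypergraphs.

\begin{definition}
  Let $1\le N\le n$ and $q\in\{1,k\}$. An \emph{$(N,q)$-system} is a $\theta$-spread family on a set
  $R$ with $|R|\le N$, such that $\sum_v(1-y(v))\le\theta N$ and, for all $w\in\D^R$,
  \begin{equation}\label{eq:system}
    \sum_ey_e\big(1-\re w(e)\big)\ge g\min_{\omega^q=1}\sum_{v\in R}\big(1-\re\bar\omega w_v\big)-\theta N .
  \end{equation}
  Here $g>0$ and the exponent in $\theta=\delta^c$ depend only on $k$ and $\gamma$. A nonempty
  family $\cA\subseteq2^R$ is \emph{closed} if $S\cup e\in\cA$ whenever $S\in\cA$ and $e$ is an edge
  disjoint from $S$.
\end{definition}

Fix an $(N,q)$-system. Let $\mu_\sigma$ be the product measure on $2^R$ in which each vertex appears
with probability $\sigma$, and put $h_\cA(\sigma)=-\log\mu_\sigma(\cA)$. Let $\cM$ be the family of
disjoint unions of edges of the system. It is closed.

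\begin{lemma}\label{lem:start}
  $h_\cM(1/4)\le\delta^cN$.
\end{lemma}

\begin{proof}
Let $S$ have law $\mu_{1/4}$, and let $L(S)$ be the least number of vertices whose removal puts $S$
in $\cM$. We claim that $\E L(S)\le\delta^cN$. If $|R|<\theta^{-1/2}$, then every $v$ with
$y(v)>\theta^{1/2}$ is itself an edge, and there are at most $2\theta N$ other vertices. Otherwise,
give each edge $e\subseteq S$ the weight $4^{|e|-1}y_e$. By Lemma~\ref{lem:conc}, with probability at
least $1-n^{-9}$ every $v\in S$ has total weight $y(v)\pm\delta^c$. Rescale slightly and apply
Lemma~\ref{lem:nibble} with $f=1$ to get the claim.

Removing vertices from a set increases its $\mu_{1/4}$-measure. Hence, by Jensen's inequality,
\[
  n^{-3\E L(S)}\le\E\,n^{-3L(S)}\le\mu_{1/4}(\cM)(1+n^{-3})^{|R|}. \qedhere
\]
\end{proof}

\subsection{Influences}

For $B\subseteq R$, let $\Pi_B$ be the conditional expectation under $\mu_\sigma$ given $S\sm B$ and
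the residue of $|S\cap B|$ modulo $q$. In the next lemma it is essential that the bound is linear in
$\Lambda$.

\begin{lemma}[Influence Lemma]\label{lem:influence}
  Let $\cA$ be closed, let $\frac14\le\sigma\le\frac34$, and suppose that $h_\cA(\sigma)\le\Lambda$
  and $-h_\cA'(\sigma)\le\Lambda$. Then there are numbers $\iota_v\ge0$ with
  $\sum_v\iota_v\le C\Lambda+\delta^cN$ such that, for every $B\subseteq R$,
  \[
    \|1_\cA-\Pi_B1_\cA\|_{L^2(\mu_\sigma)}^2\le\mu_\sigma(\cA)\sum_{v\in B}\iota_v .
  \]
\end{lemma}

\begin{proof}
We turn $\cA$ into a random function $w:R\to\D$, using the measurement argument of Brand\~ao and
Harrow~\cite{BH}. Let $\nu$ be $\mu_\sigma$ conditioned on $\cA$, and regard $\psi(S)=\sqrt{\nu(S)}$
as a unit vector in $(\mathbb{C}^2)^{\otimes R}$. Let $u_1,\dots,u_6$ be the vectors $(1,0)$,
$(0,1)$, $(1,\pm1)/\sqrt2$ and $(1,\pm i)/\sqrt2$. The matrices $\frac13u_ju_j^*$ sum to the identity
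and span all $2\times2$ matrices. Define a random element $O\in[6]^R$ by
\[
  \Prob(O=o)=3^{-|R|}\Big|\Big\langle\bigotimes_vu_{o_v},\psi\Big\rangle\Big|^2 ,
\]
and take $T$ from Lemma~\ref{lem:pin}. Let $\tilde\psi\in(\mathbb{C}^2)^{\otimes(R\sm T)}$ be the
random unit vector obtained by contracting $\psi$ with $\bigotimes_{v\in T}u_{O_v}$ and normalizing.
Write $\langle M\rangle=\langle\tilde\psi,M\tilde\psi\rangle$. Two facts follow directly from the
definitions.
\begin{itemize}
  \item[(a)] If $M$ acts on the coordinates outside $T$, then $\E\langle M\rangle=\langle\psi,M\psi\rangle$.
  \item[(b)] If $e\cap T=\emptyset$ and $M=\sum_jf(j)\frac13u_ju_j^*$, then
    $\langle M^{\otimes e}\rangle=\E[\prod_{v\in e}f(O_v)\mid O_T]$.
\end{itemize}
For $v\notin T$, let $a_v,b_v,z_v$ be the values of $\langle\cdot\rangle$ on the matrices
\[
  M_0=\frac1{1-\sigma}\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
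  M_1=\frac1{\sigma}\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad
  M_+=\frac1{\sqrt{\sigma(1-\sigma)}}\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
acting at $v$. Put $t_v=b_v-a_v$ and $s_v=(a_v+b_v)/2$. Since $(1-\sigma)a_v+\sigma b_v=1$, we have
$a_v=1-\sigma t_v$, $s_v=a_v+t_v/2$, $|t_v|\le4$ and $\frac23\le s_v\le2$. Cauchy-Schwarz gives
$|z_v|\le\sqrt{a_vb_v}\le s_v$, so $w_v=z_v/s_v$ lies in $\D$. Set $w_v=1$ for $v\in T$.

First we bound the $t_v$. Given $O_T$, choose $S'\subseteq R\sm T$ with law $|\tilde\psi|^2$. Then
$\sigma(1-\sigma)t_v=\Prob(v\in S'\mid O_T)-\sigma$. By (a), the unconditional law of $S'$ is the
projection of $\nu$. Its relative entropy with respect to the product measure is at most
$h_\cA(\sigma)$, and conditioning on $O_T$ adds at most $|T|\log6$ on average. Superadditivity of
relative entropy and Pinsker's inequality give the first of the bounds
\begin{equation}\label{eq:t}
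  \sum_{v\notin T}\E t_v^2\le C\Lambda+\delta^cN,\qquad
  \sum_{v\notin T}\E t_v=-h_\cA'(\sigma)+O(|T|)\le\Lambda+\delta^cN .
\end{equation}
The second follows by differentiating $\mu_\sigma(\cA)$.

Next we use that $\cA$ is closed. If $\psi(S)\ne0$ and an edge $e$ is disjoint from $S$, then
$\psi(S\cup e)=(\frac\sigma{1-\sigma})^{|e|/2}\psi(S)$. Therefore
$\langle\psi,M_+^{\otimes e}\psi\rangle=\langle\psi,M_0^{\otimes e}\psi\rangle$. By (a), (b) and the
choice of $T$,
\[
  \sum_{e\cap T=\emptyset}y_e\,\E\big[a(e)-\re z(e)\big]\le\delta^cN .
\]
For every edge $e$ disjoint from $T$ we have
\[
  (2/3)^k\big(1-\re w(e)\big)\le s(e)-\re z(e)\le a(e)-\re z(e)+\frac12\sum_{v\in e}t_v+C\sum_{v\in e}t_v^2 .
\]
Sum this with the weights $y_e$. The edges meeting $T$ have total weight at most $|T|$, and
$\sum_v(1-y(v))\le\theta N$. So \eqref{eq:t} and \eqref{eq:system} give a $q$th root of unity
$\omega$, depending on $O_T$, such that
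\[
  \E\sum_v(1-\re\bar\omega w_v)\le C\Lambda+\delta^cN .
\]
Put $\iota_v=\E(1-\re\bar\omega w_v)$ for $v\notin T$ and $\iota_v=1$ for $v\in T$.

It remains to check the last assertion for $B$ disjoint from $T$. Let $P_v$ be the orthogonal
projection onto $(\sqrt{1-\sigma},\bar\omega\sqrt\sigma)$ at the coordinate $v$. Then
\[
  \langle1-P_v\rangle=\sigma(1-\sigma)(a_v+b_v-2\re\bar\omega z_v)\le1-\re\bar\omega w_v .
\]
Identify $L^2(\mu_\sigma)$ with $(\mathbb{C}^2)^{\otimes R}$ by $f\mapsto f\sqrt{\mu_\sigma}$. The
range of $\prod_{v\in B}P_v$ consists of the functions $\bar\omega^{|S\cap B|}f(S\sm B)$, which are
fixed by $\Pi_B$. Hence $1-\Pi_B\le\sum_{v\in B}(1-P_v)$ as operators, for every $\omega$. By (a),
$\langle\psi,(1-\Pi_B)\psi\rangle\le\sum_{v\in B}\iota_v$.
\end{proof}

\subsection{Cubes}

In the applications, a vertex $v$ that we wish to absorb lies outside $R$, and its \emph{petals} are
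the traces on $R$ of some edges of $H$ through $v$.

\begin{definition}
  A \emph{request} is a nonempty set of at most $3k$ vertices. We consider pairwise disjoint
  requests in which every vertex has $\ell$ \emph{petals}. These are subsets of $R$ of size at most
  $k-1$, and of size exactly $k-1$ if $q=k$. All petals are pairwise disjoint.

  A set $S\subseteq R$ \emph{serves} a collection of requests if the following holds. Whenever $Y$ is
  a subset of their union which meets each of them in a multiple of $q$ vertices, we can choose a
  petal inside $S$ for each $v\in Y$ so that removing these petals from $S$ leaves a member of $\cM$.
\end{definition}

\begin{lemma}[Cube Lemma]\label{lem:cube}
  There is a $c>0$ such that, among any $m$ requests with $\delta^cN\le m\le n$, at least
  $m/\ell^{4k}$ are served by one set $S$.
\end{lemma}

\begin{proof}
Let $\Lambda=\delta^cN$ dominate the error terms in Lemmas~\ref{lem:start}
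and~\ref{lem:influence}, and assume that $m\ge\ell^{4k}\Lambda$. For a closed family $\cA$ and a
request $J$, let $\cA^J$ consist of the sets $S$ with the following property: for every
$Y\subseteq J$ with $q\,|\,|Y|$, some choice of one petal inside $S$ for each $v\in Y$ can be removed
from $S$ to leave a member of $\cA$. Then $\cA^J\subseteq\cA$, and $\cA^J$ is closed if it is
nonempty. We start from $\cM$ and apply this operation to $\lceil m/\ell^{4k}\rceil$ requests in
turn. Any member of the last family serves all of them, so we only need to keep the family nonempty.

Define the potential
\[
  \Phi(\cA)=\min_{1/4\le\sigma\le3/4}\big(h_\cA(\sigma)+10\Lambda(\sigma-\tfrac14)\big).
\]
We have $\Phi(\cM)\le\Lambda$. Suppose that $\Phi(\cA)\le2\Lambda$ and that at least $m/2$ requests
are unused. A minimizing $\sigma$ is less than $3/4$, so $h_\cA(\sigma)\le2\Lambda$ and
$-h_\cA'(\sigma)\le10\Lambda$. Write $\mu=\mu_\sigma$ and $f=1_\cA$. By Lemma~\ref{lem:influence},
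some unused request $J$, the union of whose petals is $B$, satisfies
\[
  \|f-\Pi_Bf\|^2\le C\mu(\cA)\Lambda/m .
\]

Fix $Y\subseteq J$ with $q\,|\,|Y|$. Let $\phi(S)$ be obtained from $S$ by removing, for each
$v\in Y$, the first petal of $v$ contained in $S$. Given $S\sm B$ and $|S\cap B|$ modulo $q$, the
probability that $\phi(S)$ is undefined is at most $C(1-4^{-k})^\ell\le n^{-6}$. Separating the cases
$\Pi_Bf<\frac12$ and $\Pi_Bf\ge\frac12$, we find that
\[
  \mu\big(S\in\cA,\ \phi(S)\text{ undefined}\big)\le4\|f-\Pi_Bf\|^2+2n^{-6}\mu(\cA).
\]
The map $\phi$ preserves $\Pi_Bf$, is at most $\ell^{3k}$-to-one, and changes the measure of a set by
a bounded factor. If $S\in\cA$ and $\phi(S)\notin\cA$, then $|f-\Pi_Bf|\ge\frac12$ at $S$ or at
$\phi(S)$. So this event has measure at most $C\ell^{3k}\|f-\Pi_Bf\|^2$. Summing over $Y$ and using
$\Lambda/m\ge n^{-2}$, we get
\[
  \mu(\cA^J)\ge(1-C\ell^{3k}\Lambda/m)\,\mu(\cA)\ge\tfrac12\mu(\cA).
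\]
Thus $\Phi(\cA^J)\le\Phi(\cA)+C\ell^{3k}\Lambda/m$. After fewer than $m/\ell^{4k}$ steps the
potential is still at most $2\Lambda$, so the next step can be made.
\end{proof}

Let $M=\ell^{4k+1}$. Applying the lemma repeatedly to the requests not yet served gives the
following.

\begin{cor}\label{cor:cube}
  Suppose that the same requests, at most $n$ in number, have petals in each of $M$ given
  $(N,q)$-systems. Then all but $\delta^cN$ of them can be divided among the systems so that the
  share of each system is served by one subset of its ground set.
\end{cor}

\section{Absorbing sets}\label{sec:absorb}

In this section we prove Proposition~\ref{prop:absorb}. Disjoint random sets are always obtained by
labeling the vertices independently, and the \emph{density} of such a set is the probability that an
eligible vertex belongs to it. Let $\rho'=\rho/3M$.

\begin{definition}
  Let $Y,U,P\subseteq V$ be disjoint. We say that $U$ \emph{strongly absorbs} $Y$ if there is a
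  $W\subseteq U$ such that $W\cup Y'$ is matchable for every $Y'\subseteq Y$ with
  $k\,|\,|W\cup Y'|$. We say that $(U,P)$ \emph{absorbs} $Y$ if there is a $W\subseteq U$ such that,
  for every $Y'\subseteq Y$, the set $W\cup Y'\cup P'$ is matchable for some $P'\subseteq P$. We call
  $W$ the \emph{base} and $P$ the \emph{pool}.
\end{definition}

\subsection{Absorbing Most Vertices}

\begin{lemma}\label{lem:large}
  Let $Y,U\subseteq V$ be disjoint random sets of densities $\alpha\in[\xi^2,\xi]$ and $\rho$. It is
  likely that $U$ strongly absorbs a subset of $Y$ which omits at most $\delta^cn$ vertices of $Y$.
\end{lemma}

\begin{proof}
Inside $U$ choose disjoint random sets $Z$, of density $4k\alpha$, and $R_1,\dots,R_{2M}$, of density
$\rho'$. We first show that each $R=R_i$ is likely to carry an $(n,k)$-system.

Give every $k$-subset $f$ of $V$ the weight $x^*_f=\binom{n-1}{k-1}^{-1}$. Both $x$ and $x^*$ sum to
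one at each vertex, and $|\chi(f)-m(\chi)^k|^2\le k\sum_{v\in f}|\chi_v-m(\chi)|^2$ for
$\chi:V\to\T$. So for either weighting, the weighted $\ell^2$ norm of $\chi(f)-1$ differs from
$\sqrt{n/k}\,|m(\chi)^k-1|$ by at most $(k\sum_v|\chi_v-m(\chi)|^2)^{1/2}$. By \eqref{eq:gap}, there
is a constant $g'>0$ with
\[
  \sum_ex_e(1-\re\chi(e))\ge g'\sum_fx^*_f(1-\re\chi(f)).
\]
Apply Lemma~\ref{lem:sample} with coefficients $x-g'x^*$ and $\zeta=1_R/\rho'$. Put
$y_e=(\rho')^{1-k}x_e$ for $e\in H[R]$. It is likely that every $w\in\D^R$, with mean $z$, satisfies
\[
  \sum_ey_e(1-\re w(e))\ge c|R|(1-\re z^k)-\delta^cn .
\]
On $\D$ we have $1-\re z^k\ge c\min_{\omega^k=1}(1-\re\bar\omega z)$, which gives \eqref{eq:system}.
By Lemma~\ref{lem:conc} it is likely that $y(v)=1\pm\delta^c$ for all $v\in R$. A slight rescaling
now produces an $(n,k)$-system.

Give the weight $(\rho')^{1-k}x_e$ also to each edge with one vertex in $Y\cup Z$ and the rest in
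$R$. By Lemma~\ref{lem:conc}, the total weight is likely to be at least $1/2$ at each vertex of
$Y\cup Z$ and at most $C\alpha/\rho'\le\ell^{-2}$ at each vertex of $R$. So Lemma~\ref{lem:haxell}
gives $\ell$ petals in $R$ to each vertex of $Y\cup Z$. Assume that all this holds for every $R_i$,
that $|Y|\ge\alpha n/2$, and that $|Z|\ge3k|Y|$.

We use $Z$ to pass residues modulo $k$ between requests. Take a rooted binary tree with $|Y|$ nodes
and depth at most $\log_2n$. Assign the vertices of $Y$ to the nodes by a random bijection. Choose
disjoint random $(k-1)$-subsets of $Z$, called \emph{groups}: one for each edge of the tree, shared
by its two ends, and further ones so that each node has three groups. The request of a node consists
of its vertex of $Y$ and its groups. The requests at even depth are disjoint, and we apply
Corollary~\ref{cor:cube} to them with $R_1,\dots,R_M$, by a rule that depends only on their unordered
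collection. We treat the requests at odd depth in the same way with the other $M$ systems.

Each parity class contains at least $|Y|/4$ nodes. By symmetry, a given node is left unserved with
probability at most $4\delta^cn/|Y|$. Call a node \emph{good} if it and all its ancestors are served.
We can fix an outcome in which at most $\ell\delta^cn$ nodes are not good. Let $Y^\circ$ be the set of
vertices of $Y$ at good nodes. Let $W$ be the union of the $2M$ serving sets and the groups on tree
edges joining good nodes.

Suppose that $Y'\subseteq Y^\circ$ and $k\,|\,|W\cup Y'|$. Process the good nodes from the leaves to
the root. A node takes its own vertex if that lies in $Y'$, and takes what its good children left in
the groups it shares with them. Unless it is the root, it then takes enough of the group shared with
its parent to reach a multiple of $k$. The serving sets are matchable, so the number of vertices taken
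by the root is also a multiple of $k$. Each vertex taken forms an edge with each of its petals. Hence
$W\cup Y'$ is matchable, and $U$ strongly absorbs $Y^\circ$.
\end{proof}

\subsection{Absorbing Most of a Small Set}

The next lemma has an error relative to $|E|$, however small the set $E$ is. Its pool lies outside
$E$ and may be much sparser than $Y$. This is what will allow us to iterate.

\begin{lemma}\label{lem:small}
  Let $E\subseteq V$ with $1\le|E|\le\delta^{c_0}n$, where $c_0>0$ is a constant. Let $Y\subseteq E$,
  $U\subseteq V$ and $P\subseteq V\sm E$ be disjoint random sets of densities $\alpha$, $\rho$ and
  $\beta$, where $\alpha,\beta\in[\xi^2,\xi]$. It is likely that $(U,P)$ absorbs a subset of $Y$ which
  omits at most $\delta^c|E|$ vertices of $Y$.
\end{lemma}

\begin{proof}
Let $\beta'=\beta/3M$. Choose $M$ disjoint random subsets of $U$ of density $\rho'$, and split $P$
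randomly into $3M$ sets of density $\beta'$. From one of the former, $U_1$, and three of the latter,
$P_1,P_2,P_3$, we shall build a system with petals for $Y$.

\medskip\noindent\emph{Step 1: slowly decaying weights.} We let the weights decrease gradually away
from $E$, in the spirit of Agmon's estimates~\cite{Agm}. Let $\tau=\beta'/5\rho'$ and
$\kappa=\gamma_1/2k$, and let $L$ be least with $(1-\kappa)^L\le\tau$. Starting from $F_0=E$, define
\[
  a_i(v)=\sum_{e\ni v,\ e\cap F_i\ne\emptyset}x_e,\qquad F_{i+1}=\{v:a_i(v)\ge\tau\}.
\]
Then $F_i\subseteq F_{i+1}$ and $|F_{i+1}|\le k|F_i|/\tau$. Since $L\le C\log\log n$,
\begin{equation}\label{eq:N}
  N:=\ell|F_L|\le e^{C(\log\log n)^2}|E|\le n/2 .
\end{equation}
For $0\le i<L$ put $\pi_i=\kappa(1-\kappa)^i$ and $I_i=F_{i+1}$. Put $\pi_L=(1-\kappa)^L$ and
$I_L=F_L$. The $\pi_i$ sum to one. For each $i$ and each $e\in H$ meeting $F_i$, create a
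\emph{typed edge} $(e,i)$ of weight $\pi_ix_e$. Its vertices in $I_i$ are \emph{inner} and its other
vertices are \emph{outer}. Let $\inn(v)$ and $\out(v)$ be the total weights of the typed edges in
which $v$ is inner and outer. Then $\out(v)\le2\tau$ for all $v$, $\out(v)=0$ on $E$, and
$\inn(v)\ge\pi_L\ge\tau/2$ on $F_L$.

For $\chi:F_L\to\T$ let
\[
  m_i=\sum_{v\in F_i}|\chi_v-1|^2,\qquad \cE_i=\sum_{e\cap F_i\ne\emptyset}x_e|\chi(e\cap I_i)-1|^2 .
\]
Apply \eqref{eq:dirichlet} with $F=I_i$. For $i<L$ the edges missing $F_i$ contribute at most
$k(m_{i+1}-m_i)$, so $\cE_i\ge\gamma_1m_{i+1}-k(m_{i+1}-m_i)$. Also $\cE_L\ge\gamma_1m_L$. Write
$m^*=\sum_{i<L}\pi_im_{i+1}+\pi_Lm_L$. Summation by parts gives
$\sum_{i<L}\pi_i(m_{i+1}-m_i)\le\kappa m^*$. Therefore
\begin{equation}\label{eq:agmon}
  \sum_{i=0}^L\pi_i\cE_i\ge\frac{\gamma_1}2\,m^*\ge\frac{\gamma_1}2\sum_{v\in F_L}\inn(v)|\chi_v-1|^2 .
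\end{equation}

\medskip\noindent\emph{Step 2: sampling the vertices.} Let $\theta_1=\delta^{c_1}$, where $c_1$ is a
small constant, and let $F^+=F_L\cup\{v:\out(v)\ge\theta_1\}$. Since $\sum_v(\inn(v)+\out(v))\le k|F_L|$,
we have $|F^+|\le N/\theta_1$. Create an \emph{inner site} for each $v\in F_L$, with load $\inn(v)$.
Create an \emph{outer site} for each $v\in F^+\sm E$, with load $2\out(v)+\theta_1$. The vertices
outside $F^+$ are called \emph{ports}.

Regard a typed edge as a set of sites, by replacing its inner and outer vertices with the
corresponding sites and ignoring its ports. At the outer site of $v$, add a singleton \emph{dummy
edge} of weight $\out(v)+\theta_1$. Call the resulting weights $b_e$. The total weight at each site
is its load.

For a $\T$-valued function $\chi$ on the sites, let $\cE=\sum_eb_e|\chi(e)-1|^2$. The dummy edges and
the triangle inequality give $\sum_i\pi_i\cE_i\le k\cE$, where $\cE_i$ is computed on the inner
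sites. They also give $\sum_s\load(s)|\chi_s-1|^2\le2\cE$, where the sum is over the outer sites.
With \eqref{eq:agmon} this yields, for a constant $g>0$,
\begin{equation}\label{eq:sites}
  \sum_eb_e(1-\re\chi(e))\ge g\sum_s\load(s)(1-\re\chi_s).
\end{equation}

Choose a random set $R$ of sites which contains $s$ with probability $p_s=\rho'\load(s)$. We do this
by thinning $U_1$ for the inner sites and $P_1$ for the outer sites. This is possible because outer
sites have $p_s\le5\tau\rho'=\beta'$. Distinct sites of $R$ then belong to distinct vertices, and it
is likely that $|R|\le N$. Let $\zeta_s=1_R(s)/p_s$ and $y'_e=\rho'b_e\zeta(e)$.

We apply Lemma~\ref{lem:sample} to \eqref{eq:sites}, with the inner and outer sites as the two
classes, and we apply Lemma~\ref{lem:conc} at every site and port. There are at most $2N/\theta_1$
sites and $p_s\ge\rho'\theta_1$. The exponents in these two lemmas do not depend on $c_1$. So if $c_1$
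is small enough, the following are likely:
\begin{itemize}
  \item $y'$ satisfies \eqref{eq:system} with $q=1$ and error $\theta_1N$;
  \item $y'(s)=1\pm\theta_1$ for all $s\in R$;
  \item each typed edge and each pair of sites has $y'$-weight at most $\theta_1$;
  \item the typed edges through any one port have total $y'$-weight at most $2\theta_1$.
\end{itemize}

\medskip\noindent\emph{Step 3: making the ports private.} Fix such an $R$. The labels of the ports are
independent of $R$. Let $D=\theta_1^{-1/2}$. Independently \emph{select} each typed edge with
probability $Dy'_e(\beta')^{-j}\le1$, where $j$ is its number of ports. A selected edge tosses a coin
with success probability $\beta'$ for each of its ports, and it \emph{survives} if all its coins
succeed. If a port lies in only one selected edge, we use the event that it belongs to $P_2$ as its
coin. Typed edges thus survive independently with probabilities $Dy'_e$. Give the survivors weight
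$1/D$, and keep the weights $y'_e$ of the dummy edges inside $R$.

By Chernoff's bound, the total weights are likely to be $1\pm D^{-1/3}$ at all sites of $R$ and at
most $D^{-1/2}$ at all pairs. For fixed $w$, the left side of \eqref{eq:system} changes by more than
$D^{-1/3}N$ with probability at most $2\exp(-cD^{1/3}N)$. A union bound over a $1/D$-net of $\D^R$,
of size $(CD)^{2N}$, shows that \eqref{eq:system} is likely to hold for all $w$ with error
$\delta^cN$.

Now discard every survivor that shares a port with another selected edge. The expected weight
discarded is at most $C\theta_1D(\beta')^{-k}N\le\delta^cN$. After a slight rescaling, we are
therefore likely to have an $(N,1)$-system on $R$ whose typed edges have pairwise disjoint sets of
ports, all inside $P_2$. If $S$ is a disjoint union of edges of this system, then its typed edges
form a matching of $H$. That matching covers exactly the vertices of the inner sites in $S$, together
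with a subset of $P_1\cup P_2$.

\medskip\noindent\emph{Step 4: petals.} Call $v\in F_1$ \emph{available} if its inner site is in $R$,
and call $v\notin F_1$ available if $v\in P_3$. Let $r_v$ be the probability that $v$ is available.
For $v\in F_1$ we have $r_v\ge\rho'\kappa a_0(v)$, and for $v\notin F_1$ we have
$r_v=\beta'\ge\rho'a_0(v)$. Moreover $r_v\ge\ell^{-C}$ in both cases. Give the weight
$x_e/\prod_{v\in e\sm Y}r_v$ to each edge of $H$ with one vertex in $Y$ and all others available.

The expected total weight is one at a vertex of $Y$, and at most $k\alpha a_0(v)/r_v\le C\alpha/\rho'$
at an available vertex $v$. By Lemmas~\ref{lem:conc} and~\ref{lem:haxell}, it is likely that we can
choose $\ell$ such edges at each vertex of $Y$, all disjoint outside $Y$. The petal of a chosen edge
is the possibly empty set of inner sites of its available vertices in $F_1$. Its other available
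vertices lie in $P_3$.

\medskip
It is likely that all $M$ systems and their petals exist. Apply Corollary~\ref{cor:cube}, with the
vertices of $Y$ as singleton requests. By \eqref{eq:N}, at most $\delta^c|E|$ of them are left
unserved. The served vertices are absorbed by $(U,P)$, with the vertices of the inner sites in the
serving sets as the base.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:absorb}}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Let $\alpha=\xi/\ell$ and $\beta=\xi/2\ell^3$. We first define deterministic sets
$V=E_0\supseteq E_1\supseteq\cdots$. A \emph{trial of level $j$} is a triple of disjoint random sets
$Y\subseteq E_j$, $U$ and $P$ of densities $\alpha$, $\rho$ and $\beta$. The set $P$ is drawn from $V$
if $j=0$ and from $V\sm E_j$ if $j\ge1$. A trial of level zero \emph{accepts} a largest subset of
$Y\cup P$ that $U$ strongly absorbs. A trial of level $j\ge1$ accepts a largest subset of $Y$ that
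$(U,P)$ absorbs. Ties are broken by a fixed rule. For $v\in E_j$ let
\[
  b_j(v)=\Prob(v\text{ is not accepted}\mid v\in Y),\qquad
  E_{j+1}=\{v\in E_j:b_j(v)>2^{-20}\}.
\]
Lemma~\ref{lem:large} gives $|E_1|\le\delta^{c_0}n$ for a constant $c_0>0$. Lemma~\ref{lem:small}
then gives $|E_{j+1}|\le|E_j|/2$ for $j\ge1$. In particular $E_\ell=\emptyset$.

We now run one trial for each $(j,s,a)$ with $0\le j<\ell$ and $s,a\in[\ell]$. Choose the following
disjoint random sets: a set $X^+$ of density $\xi$, sets $U_{j,s,a}$ and $U^*$ of density $\rho$, and
sets $P_{0,s,a}$ of density $\beta$. Inside $X^+$ choose disjoint sets $P_{j,s,a}$ of density $\beta$
for $j\ge1$, and let $X$ be the rest of $X^+$. It has density at least $\xi/2$. Independently for each
pair $(j,s)$, give each vertex of $X^+$ a uniformly random class in $[\ell]$, and let $Y_{j,s,a}$
consist of the vertices of $X^+\cap E_j$ of class $a$. For $j\ge1$, remove $E_j$ from $P_{j,s,a}$. Then
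$(Y_{j,s,a},U_{j,s,a},P_{j,s,a})$ is a trial of level $j$.

We claim that it is likely that every $v\in X^+\cap(E_j\sm E_{j+1})$ is accepted by a trial of level
$j$. Fix $v\in E_j\sm E_{j+1}$ and $s$. Call $a$ \emph{bad} if the trial $(j,s,a)$ would not accept
$v$ were $v$ placed in $Y_{j,s,a}$. This event depends only on the other vertices and has probability
at most $2^{-20}$. The $\ell$ trials with the given $j$ and $s$ are vertex disjoint. By
Lemma~\ref{lem:disjoint}, at least half of the classes are bad with probability at most
$2^\ell(2^{-20})^{\ell/10}=2^{-\ell}$. Suppose that this happens for no $s$ and that $v\in X^+$. The
classes of $v$ are independent of the other vertices, so they are all bad with probability at most
$2^{-\ell}$. A union bound proves the claim.

Next apply Lemma~\ref{lem:large} to $\bigcup_{s,a}P_{0,s,a}$ and $U^*$, and let $Q^*$ be the strongly
absorbed set. Each $P_{0,s,a}$ is likely to have at least $\beta n/2$ vertices. So it is likely that
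each contains a set $C_{s,a}\subseteq Q^*$ of $k-1$ vertices accepted by the trial $(0,s,a)$. Using
part of $C_{s,a}$ to correct the residue, we see that $(U_{0,s,a},C_{s,a})$ absorbs the accepted
vertices of $Y_{0,s,a}$. From now on we regard $C_{s,a}$ as the pool of this trial.

Let $A$ be the union of $X^+\sm X$, the sets $C_{s,a}$, the bases of all trials, and the base $W^*$
for $Q^*$. All the random sets together have density at most $2/\ell$, so (i) and (ii) are likely by
Lemma~\ref{lem:conc}. Fix an outcome in which all the likely events occur.

To prove (iii), let $Y\subseteq X$ with $k\,|\,|A\cup Y|$. We cover $A\cup Y$ by going through the
levels $j=\ell-1,\dots,0$. At level $j$, assign each uncovered vertex of
$(A\cup Y)\cap X^+\cap(E_j\sm E_{j+1})$ to a trial of level $j$ that accepts it. Every trial of this
level then provides a matching covering its base, its assigned vertices, and part of its pool. Its
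pool is still entirely uncovered, because the pools are disjoint and all vertices assigned so far lie
in $X^+\cap E_j$. After level zero, the uncovered part of $A\cup Y$ consists of $W^*$ and a subset of
$Q^*$. Its size is divisible by $k$, so it is matchable.
\end{proof}

\section{Avoiding perfect matchings}\label{sec:constr}

Theorem~\ref{thm:sharp} comes from two divisibility barriers.

\begin{constr}
  For $k\ge4$, label the vertices by $\mathbb{Z}_3$ so that each label is used $n/3\pm2$ times and
  the sum of all labels is nonzero. The edges are the $k$-sets whose labels sum to zero.

  For $k=3$, fix a small $a>0$ and a set $A$ of odd size $an\pm1$. Take all triples with exactly two
  vertices in $A$. Take each triple disjoint from $A$ independently with probability
  $(2a-3a^2)/(1-a)^2$.
\end{constr}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Neither $k$-graph has a perfect matching. With probability tending to one, both are
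$(d,o(1))$-regular with $d=\Theta(n^{k-1})$, and so $\Delta_2=O(d/n)$. Tuples with a repeated vertex
change $\lambda_2$ by $o(n^{k/2})$, and we ignore them.

For $k\ge4$, let $\chi_v=e^{2\pi ij/3}$ when $v$ has label $j$. The indicator of the edges is
$\frac13+\frac23\re\chi(e)$, and $p=\frac13+o(1)$. A real unit vector $f$ satisfies
$|\sum_vf(v)\chi_v|\le(1+o(1))\sqrt{n/2}$. Hence $\lambda_2\le(2^{1-k/2}+o(1))pn^{k/2}$.

For $k=3$, Hoeffding's inequality and a net show that, with probability tending to one, $\tau$
differs from its expectation by a form of norm $o(n^{3/2})$. The expectation depends only on the
components of the $f_i$ in the span of $1$ and $w=(1_A-a)/\sqrt{a(1-a)}$. The norm of a symmetric
multilinear form is attained on the diagonal~\cite{Ban}. So, up to $o(1)$, the ratio
$\lambda_2/pn^{3/2}$ is the maximum of $|3\alpha\beta^2D+\beta^3Q|$ over $\alpha^2+\beta^2=1$, where
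$D$ and $Q$ are the limiting means of $w(v_1)w(v_2)$ and $w(v_1)w(v_2)w(v_3)$ over ordered edges.
These are
\[
  D=\frac{1/2-a}{1-a},\qquad Q=\frac{2a^3-3a^2/2}{(a(1-a))^{3/2}}=O(\sqrt a).
\]
Since $3\alpha\beta^2\le2/\sqrt3$, the maximum is at most $1/\sqrt3+O(\sqrt a)$.
\end{proof}

\section{Perfect Matchings and the Second Eigenvalue}\label{sec:eigen}

We prove Theorem~\ref{thm:eigen} by showing that its eigenvalue condition forces a gap. For an
exchangeable random vector $(z_1,\dots,z_k)$ define
\[
  T(f_1,\dots,f_k)=\E\prod_if_i(z_i),\qquad B(f_1,\dots,f_k)=T(f_1,\dots,f_k)-\prod_i\E f_i(z_1).
\]
Let $\lambda$ be the supremum of $|B|$ over bounded real functions with $\E f_i(z_1)^2\le1$. For a
uniformly random ordered edge of a $(d,o(1))$-regular $k$-graph, we have
$\lambda\le(1+o(1))\lambda_2/pn^{k/2}+o(1)$. We begin with exact obstructions.

\begin{lemma}\label{lem:atom}
  Let $z$ be a random element of $\T$ and let $m=\inf_{j\ge1}|\E z^j|$. If $m>1/2$, then $z$ takes
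  some value with probability at least $m$.
\end{lemma}

\begin{proof}
Let $z'$ be an independent copy of $z$. For $\zeta\in\T$, the Ces\`aro mean of
$|\E z^j|^2\bar\zeta^{\,j}$ is $\Prob(z/z'=\zeta)$. Let $p_1\ge p_2\ge\cdots$ be the masses of the
atoms. Taking $\zeta=1$ gives $\sum p_i^2\ge m^2$, which settles the case of at most one atom.
Otherwise let $\zeta$ be the ratio of two heaviest atoms, and average $|\E z^j|^2$ with the
nonnegative weights $1-\re\zeta^j$. This gives
\[
  m^2\le\sum p_i^2-p_1p_2\le p_1^2+p_2(1-2p_1).
\]
If $p_1<1/2$, the right side is at most $p_1(1-p_1)\le1/4$. So $p_1\ge1/2$, and then $p_1\ge m$.
\end{proof}

\begin{lemma}\label{lem:exact}
  Let $k\ge3$ and let $(z_1,\dots,z_k)\in\T^k$ be exchangeable. If $z_1\cdots z_k=1$ almost surely and
  $z_1$ is not almost surely constant, then $\lambda\ge c_k$.
\end{lemma}

\begin{proof}
Suppose that $\lambda<c_k$. Let $\mu_j=\E z_1^j$ and $m=\inf_{j\ge1}|\mu_j|$. We first show that $m$
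is large. Extend $B$ multilinearly to complex functions. For $f(z)=z^j$ we have
$B(f,\dots,f)=1-\mu_j^k$. After multiplying $f$ by a unit scalar, we can write $f=ae_1+ibe_2$, where
$e_1,e_2$ are real and orthonormal, $a\ge b\ge0$, $a^2+b^2=1$ and $a^2-b^2=|\mu_{2j}|$.

The value of $B$ on $k$ copies of $e_1\cos\phi+e_2\sin\phi$ is a real trigonometric polynomial of
degree at most $k$, bounded by $\lambda$. By the Duffin-Schaeffer inequality
(see~\cite[Section 6.2]{Boas}), its absolute value at $\phi=iy$ is at most $\lambda\cosh ky$. Taking
$\tanh y=b/a$, and a limit if $a=b$, we get
\[
  1-|\mu_j|^k\le\frac\lambda2\big((a+b)^k+(a-b)^k\big)=\lambda2^{k/2-1}\big(t^{k/2}+(1-t)^{k/2}\big),
\]
where $t=(a+b)^2/2$ satisfies $t^2+(1-t)^2=1-|\mu_{2j}|^2/2\le1-m^2/2$. For $k\ge4$ it follows that
$1-m^k<1-m^2/2$, so $m>1/\sqrt2$. For $k=3$, Cauchy-Schwarz gives
$1-m^3<\sqrt{2/3}\sqrt{1-m^2/2}$. This fails both for $m\le1/2$ and for $1/2\le m\le3/5$, so $m>3/5$.

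By Lemma~\ref{lem:atom}, $z_1$ has an atom $\omega$ of mass at least $m$. Let $A=\T\sm\{\omega\}$ and
$u=1-1_A$, and from now on let $a=\Prob(z_1\in A)$. Then $0<a\le1-m$. Since $z_1\cdots z_k=1$,
\begin{equation}\label{eq:cases}
  T(1_A,u,\dots,u)=0\ \text{ if }\omega^k=1,\qquad T(u,\dots,u)=0\ \text{ if }\omega^k\ne1 .
\end{equation}
Let $w=(1_A-a)/\sqrt{a(1-a)}$ and $D=T(w,w,1,\dots,1)$, so that $|D|\le\lambda$.

Suppose that $k=3$. Put $Q=T(w,w,w)$ and $r=\sqrt{a/(1-a)}\le\sqrt{2/3}$. The functions $1_A$ and $u$
are proportional to $r+w$ and $1-rw$. So \eqref{eq:cases} says that $1=(2-r^2)D-rQ$ or
$1=-3r^2D+r^3Q$. In either case $1\le2|D|+\sqrt{2/3}\,|Q|$. Evaluating $B$ on three copies of
$\sqrt{1/3}\pm\sqrt{2/3}\,w$ gives
\[
  \lambda\ge\frac1{\sqrt3}\Big(2|D|+\frac{2\sqrt2}3|Q|\Big)\ge\frac1{\sqrt3},
\]
a contradiction.

Suppose that $k\ge4$. If $\omega^k\ne1$, then $\lambda\ge(1-a)^{k/2}\ge2^{-k/4}\ge c_k$. If
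$\omega^k=1$, then the number of $z_i$ in $A$ is never one. Hence
$\Prob(z_1,z_2\in A)\ge a/(k-1)$. Together with \eqref{eq:cases}, this gives
\[
  \lambda\ge D\ge\frac{1/(k-1)-a}{1-a}\qquad\text{and}\qquad\lambda\ge\sqrt a\,(1-a)^{(k-1)/2}.
\]
The first bound is at least $1/k$ when $a\le(k-1)^{-2}$. The second is log-concave in $a$. It is at
least $1/k$ at $a=(k-1)^{-2}$, and at least $0.54\cdot2^{-(k-1)/4}\ge c_k$ at $a=1-1/\sqrt2$. So
$\lambda\ge c_k$ in every case, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:eigengap}
  For $k\ge3$ and $\epsilon>0$ there is a $\gamma>0$ such that every $(d,\gamma)$-regular $k$-graph
  with $\lambda_2(H)\le(c_k-\epsilon)pn^{k/2}$ has $\gamma(H)\ge\gamma$.
\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples with $\gamma\to0$, and labelings $\chi$ which violate
the inequality defining the gap. Let $e=(v_1,\dots,v_k)$ be a random ordered edge, so that
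$\lambda\le c_k-\epsilon+o(1)$. Multiply $\chi$ by a $k$th root of unity so that $h=|\chi-1|$ has the
smallest possible value of $s^2=\E h(v_1)^2$. Then $s>0$ and $\E|\chi(e)-1|^2=o(s^2)$. After passing
to a subsequence, there are two cases.

First suppose that $\E h(v_1)=o(s)$. We have $h(v_1)\le|\chi(e)-1|+\sum_{i\ge2}h(v_i)$. Multiplying by
$h(v_1)$ and taking expectations gives $\E h(v_1)h(v_2)\ge(1-o(1))s^2/(k-1)$. For $k\ge4$ this yields
$\lambda\ge1/(k-1)-o(1)$, a contradiction. For $k=3$ let $f=\alpha+\beta h/s$, where
$\alpha=\sqrt{1/3}$ and $\beta=\sqrt{2/3}$. Then $f$ has norm $1+o(1)$ and mean $\alpha+o(1)$. Since
$h\ge0$, we get $B(f,f,f)\ge\frac32\alpha\beta^2-o(1)=1/\sqrt3-o(1)$, which is also a contradiction.

Now suppose that $\E h(v_1)/s$ is bounded away from zero. We produce a random vector that contradicts
Lemma~\ref{lem:exact}. The bound $\lambda\le c_k-\epsilon$ passes to limits in distribution, first for
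bounded continuous functions and then for bounded measurable ones by approximation. It is also
preserved when the same function is applied to every coordinate.

If $s$ is bounded away from zero, take a subsequential limit of $(\chi_{v_1},\dots,\chi_{v_k})$. The
product of its coordinates is one. They are not constant, since a constant value would be a $k$th
root of unity, contrary to the minimality of $s$. If $s\to0$, take instead a subsequential limit
$(t_1,\dots,t_k)$ of $(\arg\chi_{v_i}/s)_{i\le k}$, with arguments in $(-\pi,\pi]$. These vectors have
bounded second moments, so the limit exists and $\E|t_1|>0$. Moreover $t_1+\dots+t_k=0$ almost
surely, so $\E t_1=0$ and $t_1$ is not constant. For a suitable real $r$, the vector
$(e^{irt_1},\dots,e^{irt_k})$ contradicts Lemma~\ref{lem:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Take $\gamma$ from Lemma~\ref{lem:eigengap} and apply Theorem~\ref{thm:main}, decreasing $\eta$ if
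necessary so that $\eta\le\gamma$.
\end{proof}

\end{document}
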